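\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\e{\varepsilon}
\def\cC{\mathcal C}
\def\cO{\mathcal O}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{q}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Partially hyperbolic Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct closed symplectic manifolds that carry partially hyperbolic Hamiltonian diffeomorphisms. It follows that there are non-empty $C^1$-open sets of Hamiltonian diffeomorphisms which have no elliptic periodic points and whose metric entropy is bounded away from zero. The examples are commutators of two symplectic isotopies of a flat torus bundle over a surface.
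\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold. A diffeomorphism of $M$ is {\it Hamiltonian} if it is the time-one map of the isotopy generated by a smooth function $[0,1]\times M\to\R$. These diffeomorphisms form the group $\Ham(M,\omega)$. A diffeomorphism $F$ is {\it partially hyperbolic} if $DF$ preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ non-zero, and, for some Riemannian metric and some $\lambda>1$, unit vectors $v^\sigma\in E^\sigma$ at a common point satisfy
$$
\|DFv^s\|<\|DFv^c\|<\|DFv^u\|,\qquad \|DFv^s\|\le\lambda^{-1},\qquad \|DFv^u\|\ge\lambda .
$$

Since Poincar\'e, a typical Hamiltonian system has been expected to have many {\it elliptic} periodic orbits, that is, orbits with all multipliers on the unit circle. For symplectomorphisms with the $C^1$ topology it is known exactly what can prevent this. Extending work of Newhouse~\cite{N} and Arnaud~\cite{A}, Saghin and Xia~\cite{SX} proved that a generic symplectomorphism either has dense elliptic periodic points or is partially hyperbolic. Robust transitivity also forces partial hyperbolicity~\cite{HT}. So one would like to know whether a Hamiltonian diffeomorphism can be partially hyperbolic at all.

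The usual sources of examples, surveyed in~\cite{HP}, give no answer. Every partially hyperbolic symplectomorphism that we are aware of is homotopically non-trivial or has non-zero flux, and owes its expansion to this. Gogolev, Ontaneda and Rodriguez Hertz~\cite{GOR} enlarged the supply of partially hyperbolic diffeomorphisms by placing hyperbolic maps on the fibers of a non-trivial torus bundle over a slower map of the base. Their examples live on simply connected manifolds, and the expansion comes from the action of the base map on cohomology. We start from a fibered map of the same general kind, and use it to produce a new map, which is no longer fibered and has no topological source of expansion.

\begin{theorem}[Main Theorem]\label{thm_main}
For every $n\ge 19$ there is a closed connected symplectic manifold $(M,\omega)$ of dimension $2n$ which carries a partially hyperbolic Hamiltonian diffeomorphism.
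\end{theorem}

\begin{cor}\label{cor_main}
For these manifolds there are a number $\lambda>1$ and a non-empty $C^1$-open set $\mathcal U\subset\Ham(M,\omega)$ such that for every $f\in\mathcal U$
\begin{enumerate}
\item each periodic orbit of period $j$ has a multiplier of modulus at least $\lambda^j$, so $f$ has no elliptic periodic points;
\item no orbit of $f$ is Lyapunov stable;
\item the entropy of $f$ with respect to the normalized volume is at least $\log\lambda$.
\end{enumerate}
\end{cor}

Thus the generic existence of elliptic periodic orbits fails for Hamiltonian diffeomorphisms in every $C^r$ topology, $1\le r\le\infty$. As far as we know, these are the first such examples. Berger and Turaev~\cite{BT} found Hamiltonian diffeomorphisms of surfaces with positive metric entropy arbitrarily close to the identity, but by the Bochi--Ma\~n\'e theorem~\cite{Bo} that entropy can be removed by a $C^1$-small area preserving perturbation. Robust transitivity is discussed in Section~\ref{sec_transitive}.

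\begin{remark}
The Hamiltonian function must depend on time, because the maximum of an autonomous Hamiltonian is an elliptic fixed point. The center bundle must be non-zero, because an Anosov diffeomorphism is never homotopic to the identity.
\end{remark}

Our manifolds are aspherical and have large fundamental groups. In particular, the problem of Anosov flows on simply connected manifolds, recalled in~\cite{GOR}, is not settled here, and neither is the following one.

\begin{q}
Is there a partially hyperbolic Hamiltonian diffeomorphism of a simply connected manifold, or of a standard symplectic torus?
\end{q}

Section~\ref{sec_informal} explains the idea. Sections~\ref{sec_prelim} and~\ref{sec_commutator} reduce the Main Theorem to the construction of three symplectomorphisms. These are built in Sections~\ref{sec_fiber}--\ref{sec_correction}, and Section~\ref{sec_proof} concludes the proof.

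\section{Informal description of the construction}\label{sec_informal}

Let $\Psi$ be a partially hyperbolic symplectomorphism, in any isotopy class. In a word where $\Psi^N$ and $\Psi^{-N}$ alternate, the isotopy classes cancel. The hyperbolicity need not cancel, provided that between the letters we insert maps which put the output of each letter in general position with respect to the next one. Composing high iterates with such a transversality is an idea of Bonatti, Gogolev, Hammerlindl, Parwani and Potrie; see~\cite{BGHP}. If the inserted maps are symplectically isotopic to the identity, a suitable word is a commutator of two such maps, and is therefore Hamiltonian.

For this to be possible, the bundles $E^s$ and $E^u$ of $\Psi$ must be far from ``constant''. We take $\Psi$ on a flat torus bundle over a surface $B$, with $E^s$ and $E^u$ tangent to the fibers and with slopes which vary along $B$. An area preserving flow on $B$ that increases the slope gives the required transversality, except over finitely many saddle points of the slope.

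These exceptional fibers are the main difficulty, and no fibered choice can remove them. Indeed, the commutator would then be parallel transport over a Hamiltonian isotopy of $B$. By Floer's theorem~\cite{Fl} that isotopy has a contractible closed orbit, and over it the map of the fiber is the identity. We get around this by moving the base point slightly, by an amount which oscillates along the fiber. To be symplectic, such a map must also shear the fiber. We arrange that the shear has the favorable sign exactly where the slope fails to increase.

\section{Preliminaries}\label{sec_prelim}

{\bf Standing assumption.} {\it Manifolds, diffeomorphisms and symplectic forms are $C^\infty$. The vector field $Y$ of a Hamiltonian $H$ is defined by $\omega(Y,\cdot)=dH$. We write $\asymp$ for equality up to a uniformly bounded factor.}

We collect the facts that will be used.

\begin{enumerate}
\item[(P1)] The symplectomorphisms that are symplectically isotopic to the identity form a normal subgroup $\Symp_0(M,\omega)$ of the group of all symplectomorphisms. The commutator of two elements of $\Symp_0(M,\omega)$ has zero flux, and hence is Hamiltonian~\cite{Ba},~\cite[Chapter 10]{MS}.

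\item[(P2)] Let $\cC$ be the field of cones of a fixed small angle around a continuous line field. Suppose that $DF$ maps the non-zero vectors of $\cC$ into the interior of $\cC$ and at least doubles their lengths. Then $F$ has a dominated splitting $TM=E^{cs}\oplus E^u$ in which $E^u$ is a uniformly expanded line field~\cite[Section 2]{CP}. If $F^{-1}$ also has such a splitting, then $F$ is partially hyperbolic: $E^c$ is the intersection of the two hyperplane fields, and a suitable metric is provided by~\cite{Gou}.

\item[(P3)] Let $(f_n)$ be a subadditive sequence of continuous functions over a homeomorphism of a compact metric space. If $\lim\frac1n\int f_n\,d\nu<0$ for every ergodic invariant probability measure $\nu$, then $\sup_n\max f_n<\infty$; see~\cite{SS}.

\item[(P4)] The space $\Sym^5\R^2$ has an $SL(2,\R)$-invariant symplectic form, determined by
$$
(e^5,e'^{\,5})\mapsto\det(e,e')^5,\qquad e,e'\in\R^2 .
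$$
If $e,e'$ is a basis, then the symplectic complement of the plane spanned by $e^5$ and $e'^{\,5}$ is spanned by the monomials $e^ie'^{\,5-i}$, $1\le i\le4$.

\item[(P5)] Let $\Gamma<SL(2,\R)$. A {\it flat $\Gamma$-bundle} $P\to B$ is an $\R^2$-bundle with an atlas whose transition functions are locally constant with values in $\Gamma$. An automorphism of $P$ is {\it flat} if it is given in these charts by locally constant elements of $\Gamma$.

Suppose that $\Gamma$ also acts linearly on a symplectic vector space $(V,\omega_V)$, preserving $\omega_V$ and a lattice $\Lambda$. The same transition functions define a bundle $\pi\colon M\to B$ with fiber $V/\Lambda$, and $\omega_V$ defines a closed 2-form on $M$. If $B$ is a surface with an area form $\Omega$, then
$$
\omega_\tau=\tau\,\pi^*\Omega+\omega_V
$$
is symplectic for every $\tau>0$. A flat automorphism of $P$ that covers an area preserving diffeomorphism induces a diffeomorphism of $M$. An area preserving isotopy of $B$ lifts by parallel transport to an isotopy of $M$. All these maps preserve every $\omega_\tau$.
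\end{enumerate}

\section{The commutator construction}\label{sec_commutator}

Let $E\subset TM$ be a continuous line field. We say that a symplectomorphism $k$ {\it turns} $E$ if
$$
\omega(Dk\,v,v')\neq0\quad\text{for all $z\in M$ and all non-zero $v\in E_z$, $v'\in E_{k(z)}$}.
$$
In this case $k^{-1}$ turns $E$ as well. Consider the following assumptions $(*)$.
\begin{enumerate}
\item[$(*1)$] $\Psi$ is a partially hyperbolic symplectomorphism of $(M,\omega)$, the bundles $E^s$ and $E^u$ are one-dimensional, and $E^c$ is the symplectic complement of $E^s\oplus E^u$.
\item[$(*2)$] There are $k_s,k_u\in\Symp_0(M,\omega)$ such that $k_s$ turns $E^s$ and $k_u$ turns $E^u$.
\end{enumerate}

\begin{theorem}\label{thm_commutator}
Assume $(*)$. Then for all large $N$ the diffeomorphism
$$
F=(\Psi^{N}k_s^{-1})(\Psi^{-N}k_u^{-1})(\Psi^{N}k_s)(\Psi^{-N}k_u)
$$
is Hamiltonian and partially hyperbolic.
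\end{theorem}

\begin{proof}
Put $\ell=\Psi^Nk_s\Psi^{-N}\in\Symp_0(M,\omega)$. Then $F=\ell^{-1}k_u^{-1}\ell k_u$ is Hamiltonian by (P1).

By $(*1)$ the symplectic complements of $E^s$ and $E^u$ are $E^s\oplus E^c$ and $E^c\oplus E^u$. By $(*2)$ and compactness there are narrow closed cone fields $\cC^s$ and $\cC^u$ around $E^s$ and $E^u$ such that
$$
Dk_s^{\pm1}(\cC^s)\cap(E^s\oplus E^c)=0,\qquad Dk_u^{\pm1}(\cC^u)\cap(E^c\oplus E^u)=0 .
$$
On a compact set of unit vectors disjoint from $E^s\oplus E^c$, the direction of $D\Psi^Nv$ converges uniformly to $E^u$, and its length tends uniformly to infinity. Hence, for large $N$, the differentials of $\Psi^Nk_s^{\pm1}$ map the non-zero vectors of $\cC^s$ into the interior of $\cC^u$ and at least double their lengths. In the same way, the differentials of $\Psi^{-N}k_u^{\pm1}$ map the non-zero vectors of $\cC^u$ into the interior of $\cC^s$ and at least double their lengths.

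Thus (P2) applies to $F$ and $\cC^u$. It also applies to
$$
k_uF^{-1}k_u^{-1}=(\Psi^{N}k_s^{-1})(\Psi^{-N}k_u)(\Psi^{N}k_s)(\Psi^{-N}k_u^{-1}).
$$
So both $F$ and $F^{-1}$ have a splitting as in (P2), and $F$ is partially hyperbolic.
\end{proof}

\begin{remark}
A line field spanned by a non-vanishing symplectic vector field $X$ is not turned by any $k\in\Symp_0(M,\omega)$. Indeed, $\alpha=\omega(X,\cdot)$ is closed, and the mean of $\omega(k_*X,X)$ is a multiple of $\int k_*\alpha\wedge\alpha\wedge\omega^{n-1}=0$. For this reason one cannot take $\Psi$ to be a toral automorphism, or its product with a slower map.
\end{remark}

\section{The fiber --- a triangle group}\label{sec_fiber}

We need a cocompact Fuchsian group acting on a symplectic torus with a single most expanded direction. Put $K=\Q(\cos\frac{\pi}{21})\subset\R$. This is a totally real field of degree $6$.

\begin{prop}\label{prop_group}
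There is a subgroup $\Gamma<SL(2,\cO_K)$ which is a cocompact lattice in $SL(2,\R)$, and there are $C>0$ and $\alpha<1$ such that
\begin{equation}\label{eq_galois}
\|\sigma(\gamma)\|\le C\|\gamma\|^\alpha,\qquad\gamma\in\Gamma,
\end{equation}
for each of the five embeddings $\sigma\colon K\to\R$ other than the inclusion.
\end{prop}

The group comes from the $(14,21,42)$ triangle group, whose special arithmetic was pointed out by McMullen~\cite{Mc}. The estimate comes from the modular embedding of Cohen and Wolfart~\cite{CW}. We include the verification.

\begin{proof}
Put $\xi_j=2\cos(j\pi/42)$. The triangle group is the image in $PSL(2,\R)$ of the group generated by elliptic elements $g_1,g_2\in SL(2,\R)$ with
$$
\tr g_1=\xi_1,\qquad\tr g_2=\xi_2,\qquad\tr g_1g_2=-\xi_3 .
$$
The numbers $\xi_2$, $\xi_1^2=2+\xi_2$ and $\xi_1\xi_3$ lie in $\cO_K$. Recall that $1-\zeta$ is a unit when $\zeta$ is a root of unity whose order has two distinct prime factors. Therefore $\xi_1$ and $\xi_2$ are algebraic units. Also $\xi_3^2$ divides $7$.

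By the Cayley--Hamilton identities, the $\cO_K$-span of $1$, $\xi_1g_1$, $g_2$, $\xi_1g_1g_2$ is a ring. It is an order in a quaternion algebra $\mathcal Q$ over $K$. It contains the group $\Gamma_0$ of words with an even number of letters $g_1$, which is a cocompact lattice.

We claim that $\mathcal Q\cong M_2(K)$. The subfield $K'=K(g_2)$ is the 21st cyclotomic field, so $K'=K(\sqrt{-3})=K(\sqrt{-7})$. The element $J=\xi_1(g_1g_2-g_2g_1)$ satisfies $Jg_2=g_2^{-1}J$. Using $\xi_1^2+\xi_2^2+\xi_3^2-\xi_1\xi_2\xi_3=4$ we obtain
$$
J^2=\xi_1^2\big(\tr(g_1g_2g_1^{-1}g_2^{-1})-2\big)=2\xi_1^3\xi_2\xi_3 .
$$
We must show that this number is a norm from $K'$. By the Hasse norm theorem it is enough to check this at each place of $K$.

The two descriptions of $K'$ show that $K'/K$ is unramified at all finite places. The places above $2$ and $7$ split, since $\sqrt{-7}\in\Q_2$ and $\sqrt{-3}\in\Q_7$. At the other finite places $J^2$ is a unit, and hence a norm. At the real places $J^2$ has the sign of $\cos\theta\cos2\theta\cos3\theta$, where $\theta=j\pi/42$ and $j=1,5,11,13,17,19$. On $(0,\pi/2)$ this product is positive outside $[\pi/6,\pi/4]$, so all six signs are positive. The claim follows.

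After a conjugation in $GL(2,\R)$ we have $\mathcal Q=M_2(K)$. An order in $M_2(K)$ preserves a lattice in $K^2$ commensurable with $\cO_K^2$. So $\Gamma=\Gamma_0\cap SL(2,\cO_K)$ has finite index in $\Gamma_0$.

Now let $\sigma$ be one of the other embeddings. Since $\sigma(\xi_1^2)>0$, the matrices $\sigma(\xi_1g_1)$ and $\sigma(g_2)$ act on the hyperbolic plane as rotations of orders $42$ and $21$, and their product has order $14$. They do not commute, because $\sigma(J)\neq0$. Hence the three centers span a triangle, and the rotations are products of reflections in its sides. The angles of this triangle are integer multiples of $\pi/42$, $\pi/21$ and $\pi/14$. The conformal or anticonformal map from the original triangle onto it extends by reflection to an equivariant holomorphic or antiholomorphic self-map of the hyperbolic plane. This map is not an isometry, because $\sigma(\xi_1^2)\ne\xi_1^2$. By the Schwarz--Pick lemma and cocompactness it is $\alpha$-Lipschitz for some $\alpha<1$. Since $\|g\|=e^{d(i,gi)/2}$ for $g\in SL(2,\R)$, we obtain~\eqref{eq_galois}.
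\end{proof}

From now on we fix $\Gamma$ and put
$$
V=\bigoplus_{\sigma\colon K\to\R}\Sym^5\R^2,\qquad\Lambda=\Sym^5\cO_K^2\subset V .
$$
The group $\Gamma$ acts on each summand through the corresponding embedding. It preserves the lattice $\Lambda$ and the sum $\omega_V$ of the forms from (P4). Note that $\dim V=36$.

\section{The base --- two copies of a Birkhoff section}\label{sec_base}

In this section we construct a closed surface $(B,\Omega)$, an area preserving diffeomorphism $\psi$ of $B$, and a hyperbolic flat automorphism $A$ of a flat $\Gamma$-bundle $P\to B$ which covers $\psi$.

\subsection{The Birkhoff section}
Right multiplication by $\diag(e^{-t/2},e^{t/2})$ defines a contact, and hence transitive, Anosov flow on $W=\Gamma\backslash SL(2,\R)$. Consider the flat $\Gamma$-bundle $\Gamma\backslash(SL(2,\R)\times\R^2)$ over $W$, with the norm $|g^{-1}v|$ on the class of $(g,v)$. Parallel transport along the flow expands the line $L^u=g\,\R e_1$ by $e^{t/2}$ and contracts the line $L^s=g\,\R e_2$ by $e^{-t/2}$. Extensions of this type go back to Tomter~\cite{T}.

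In a flat chart the pair $(L^u,L^s)$ is a point of $\R P^1\times\R P^1$ off the diagonal. This gives local coordinates on every transversal to the flow, and the level sets of the two coordinates are the weak foliations. If we write $L^u=\R(1,u)$ and $L^s=\R(s,1)$, then the $SL(2,\R)$-invariant area form is
\begin{equation}\label{eq_area}
\frac{du\wedge ds}{(1-us)^2}=dX\wedge dY,\qquad\text{where}\quad(u,s)=\frac{(X,Y)}{\sqrt{1+XY}} .
\end{equation}
We use the coordinates $(X,Y)$ only near the origin. The matrix $\diag(m,m^{-1})$ acts by $(X,Y)\mapsto(m^{-2}X,m^2Y)$. In polar coordinates $(X,Y)=(r\cos\theta,r\sin\theta)$, $\theta\in\R$, a lift of this map has the form
\begin{equation}\label{eq_polar}
(r,\theta)\mapsto\big(r/\sqrt{\eta'(\theta)},\ \eta(\theta)\big).
\end{equation}
Here $\eta(\theta+\pi)=\eta(\theta)+\pi$, and $\eta'$ lies between $m^{-4}$ and $m^4$.

We use Fried's theorem~\cite{Fr} on transitive Anosov flows in dimension three. It provides finitely many periodic orbits with the following property. Blow them up, that is, pass to polar coordinates in the normal direction. Then the induced flow on the resulting compact manifold $\widehat W$ has a connected global cross-section $\Sigma$, which is transverse to the flow also along $\partial\Sigma=\Sigma\cap\partial\widehat W$. When the boundary circles are collapsed to marked points, the return map becomes pseudo-Anosov, and its invariant foliations are the traces of the weak foliations. In particular (see~\cite[Expos\'e 9]{FLP}),
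\begin{equation}\label{eq_dense}
\text{every level curve of $L^u$ or of $L^s$ in the interior of $\Sigma$ is dense in $\Sigma$.}
\end{equation}
A contact flow has no closed cross-section, so $\partial\Sigma\ne\varnothing$.

Let $\psi\colon\Sigma\to\Sigma$ be the return map. Let $P=L^u\oplus L^s$ be the pull-back of the flat bundle to $\Sigma$, and let $A$ be the flat automorphism given by parallel transport up to the first return.

\subsection{Gluing}
Let $S_0$ be a boundary circle of $\Sigma$. Over the universal cover of a collar of $S_0$, trivialize $P$ by a parallel frame of determinant one in which $L^u=\R e_1$ and $L^s=\R e_2$ along the boundary. Then $(r,\theta)$ are local coordinates. The deck transformation acts on $P$ by a diagonal matrix, and on the coordinates by the corresponding map~\eqref{eq_polar}. The same is true for $A$ and $\psi$, which take this collar to the collar of $\psi(S_0)$.

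The coordinate $\theta$ maps the lift of $S_0$ diffeomorphically onto an open interval, and we claim that this interval is $\R$. The return map permutes cyclically the circles of $\partial\Sigma$ that lie on a given torus of $\partial\widehat W$. So $S_0$ meets all orbits on its torus, including those with $\theta\in\frac\pi2\Z$. The deck transformation moves such a value of $\theta$ by a multiple of $2\pi$, which is non-zero because the action is free. This proves the claim. Hence a thin collar is the quotient of a neighborhood of $\{r=0\}$ in $[0,\infty)\times\R$ by a map~\eqref{eq_polar}.

Now allow $r$ to be negative, keeping all the formulas. The map
$$
(r,\theta)\mapsto(-r,\theta+\pi)
$$
preserves $X$ and $Y$ and commutes with all maps~\eqref{eq_polar}. It identifies the negative half of the extended collar with the collar of $S_0$ in a second copy of $\Sigma$. Doing this for every boundary circle, we glue the two copies into a closed connected surface $B$. We denote by $S\subset B$ the union of the gluing circles. The bundle $P$, the continuous splitting $L^u\oplus L^s$ and the maps $\psi$ and $A$ are defined over $B$.

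We define the smooth structure near $S$ by the coordinates $(\rho,\theta)$, where
$$
\rho=r|r|/2 .
$$
In these coordinates~\eqref{eq_polar} becomes
\begin{equation}\label{eq_darboux}
(\rho,\theta)\mapsto\big(\rho/\eta'(\theta),\ \eta(\theta)\big),
\end{equation}
which is smooth and preserves $d\rho\wedge d\theta$. Let $\Omega$ be the form~\eqref{eq_area} on the interior of the first copy and its negative on the interior of the second. Near $S$ we have $\Omega=d\rho\wedge d\theta$. Thus $\Omega$ is a smooth area form on $B$, and $\psi$ is a smooth diffeomorphism preserving it. Polar blow-up followed by gluing was used for partially hyperbolic systems in~\cite{G}.

\subsection{The fibered diffeomorphism}
Fix continuous norms on $P$ and $TB$, and put $m_n(b)=\|A^n|_{L^u_b}\|$. The return time is bounded below, so $m_n$ grows exponentially, uniformly in $b$. Also $\|A^n|_{L^s_b}\|\asymp m_n(b)^{-1}$ and $\|A^n_b\|\asymp m_n(b)$.

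\begin{lemma}\label{lemma_rate}
There is $C$ such that $\|D_b\psi^n\|\le C\,m_n(b)^{9/2}$ for all $b\in B$ and $n\ge0$.
\end{lemma}

\begin{proof}
We apply (P3) to $f_n=\log\|D\psi^n\|-\frac92\log m_n$. The set $S$ is invariant, so an ergodic measure $\nu$ gives it mass $0$ or $1$.

Off $S$ we use the coordinates $(L^u,L^s)$, in which $\psi^n$ is the projective action of $A^n$. Its derivatives at $L^u$ and $L^s$ have size $\asymp m_n^{-2}$ and $\asymp m_n^2$. So if $\nu(S)=0$, then for almost every $b$ we have $\|D_b\psi^n\|\asymp m_n(b)^2$ along the return times to a compact subset of $B\setminus S$.

On $S$ we use finitely many charts $(\rho,\theta)$. In these charts $\psi^n$ has the form~\eqref{eq_darboux} with $|m|\asymp m_n(b)$. Its derivative at $\rho=0$ is $\diag(1/\eta',\eta')$, of norm $O(m_n(b)^4)$. In both cases $\lim\frac1nf_n<0$ almost everywhere.
\end{proof}

Let $M\to B$ be the bundle with fiber $V/\Lambda$ associated with $P$ as in (P5). Then $\dim M=38$. Let $\Psi\colon M\to M$ be induced by $A$. The summand of $V$ given by the inclusion $K\subset\R$ yields a copy of $\Sym^5P$ in the vertical tangent bundle. Inside it we take the line fields
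$$
E^u=(L^u)^5,\qquad E^s=(L^s)^5 .
$$

\begin{prop}\label{prop_Psi}
For every $\tau>0$ the diffeomorphism $\Psi$ of $(M,\omega_\tau)$ satisfies $(*1)$ with these line fields.
\end{prop}

\begin{proof}
The norms of $D\Psi^n$ on $E^u$ and $E^s$ are $\asymp m_n^5$ and $\asymp m_n^{-5}$. By (P4), the symplectic complement $E^c$ of $E^s\oplus E^u$ is the sum of three invariant bundles. The first is the sum of the lines $(L^u)^i(L^s)^{5-i}$, $1\le i\le4$, where $D\Psi^n$ has norm $O(m_n^3)$. The second consists of the other five summands of $V$, where the norm is $O(m_n^{5\alpha})$ by~\eqref{eq_galois}. The third is the horizontal bundle, where the norm is $O(m_n^{9/2})$ by Lemma~\ref{lemma_rate}.

So $\|D\Psi^n|_{E^c}\|=O(m_n^\beta)$ for some $\beta<5$. Since $D\Psi^n|_{E^c}$ is symplectic, its inverse satisfies the same bound. Hence the splitting is dominated, and $\Psi$ is partially hyperbolic in an adapted metric~\cite{Gou}.
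\end{proof}

\section{Increasing the slope on the base}\label{sec_slope}

Let $L$ be either $L^u$ or $L^s$. A {\it slope chart} is an open subset of $B$ with a parallel frame of $P$ of determinant one in which $L=\R(1,U)$ for a function $U$. A change of frame changes $U$ by an increasing M\"obius transformation.

\begin{lemma}\label{lemma_form}
There is a continuous $1$-form $\vartheta$ on $B$ with a finite zero set $Z$ and with the following properties.
\begin{enumerate}
\item The slope is strictly increasing along every $C^1$ curve on which $\vartheta>0$.
\item Every point of $B\setminus Z$ lies on a smooth closed immersed curve on which $\vartheta>0$.
\item Near each point of $Z$ there are a slope chart and centered coordinates $b=(x,y)$ with $\Omega=dx\wedge dy$ such that, for some constants $c,C>0$,
\begin{gather}
|\vartheta|\le C|b|,\qquad\vartheta(x\partial_x-y\partial_y)\ge c|b|^2,\label{eq_form}\\
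c|x|^{3/2}-C|y|^{3/2}\le U(x,y)\le C|x|^{3/2}-c|y|^{3/2}.\label{eq_saddle}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Near $S$ we use the frame $(e_1,e_2)$ for $L^u$ and the frame $(e_2,-e_1)$ for $L^s$. The slopes are $u$ and $-s$. By~\eqref{eq_area}, in both cases
$$
U=w\,r\cos\theta',\qquad w=(1+|\rho|\sin2\theta)^{-1/2},
$$
where $\theta'=\theta$ or $\theta'=\theta+\pi/2$. Off $S$ we have
\begin{equation}\label{eq_dU}
|r|\,dU=w\,(\cos\theta'\,d\rho-2\rho\sin\theta'\,d\theta)+2\rho\cos\theta'\,dw .
\end{equation}
Since $dw$ is bounded, this form extends continuously over $S$, where it equals $\cos\theta'\,d\rho$. In slope charts away from $S$ we take the non-vanishing forms $dU$. On overlaps all these local forms are positive continuous multiples of one another. We let $\vartheta$ be their combination by a partition of unity. Its zeros are the finitely many points of $S$ with $\cos\theta'=0$.

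Call a curve {\it positive} if $\vartheta>0$ on it. A positive curve crosses $S$ transversely, hence at isolated times. Between these times the continuous function $U$ has positive derivative. This proves (1).

Let $b$ and $b'$ lie in the same component of $B\setminus S$. Take a short positive arc starting at $b$ and a short positive arc ending at $b'$. By~\eqref{eq_dense}, a segment of a level curve of $L$ joins interior points of these arcs. Tilting this segment slightly and rounding the corners, we obtain a positive curve from $b$ to $b'$. Through every point of $S\setminus Z$ there is a positive arc from one component of $B\setminus S$ to the other. Both directions occur, because $\cos\theta'$ takes both signs on each circle. Concatenating such curves and rounding the corners gives (2).

Finally, near a point of $Z$ write $\cos\theta'=\sin p$, where $p=\pm(\theta-\theta_0)$. By~\eqref{eq_dU}, up to a positive continuous factor,
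$$
\vartheta=p\,d\rho+2\rho\,dp+O(p^2+\rho^2).
$$
The linear area preserving field $\rho\,\partial_p+p\,\partial_\rho$ has eigenvalues $\pm1$, and the leading term of $\vartheta$ takes the value $p^2+2\rho^2$ on it. Choose linear coordinates $(x,y)$ with $\Omega=dx\wedge dy$ in which this field is $x\partial_x-y\partial_y$. Then~\eqref{eq_form} holds. Moreover,
$$
U=p\,\operatorname{sign}(\rho)\sqrt{2|\rho|}+o(|b|^{3/2}).
$$
The leading term is continuous and positively homogeneous of degree $3/2$. Away from the origin it is positive on the $x$-axis $\{\rho=p\}$ and negative on the $y$-axis $\{\rho=-p\}$. So it satisfies~\eqref{eq_saddle} strictly on the unit circle, for small $c$ and large $C$. Hence $U$ satisfies~\eqref{eq_saddle} near the origin.
\end{proof}

\begin{prop}\label{prop_q}
For every $\mu>1$ there is a smooth area preserving flow on $B$, with time-one map $q$, such that
\begin{enumerate}
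\item near each point of $Z$ its generator is $\log\mu\,(x\partial_x-y\partial_y)$;
\item the orbit segment from $b$ to $q(b)$ always lies in a slope chart, and $U(q(b))>U(b)$ for $b\notin Z$.
\end{enumerate}
\end{prop}

\begin{proof}
We first follow an argument of Calabi~\cite{C}. A closed positive curve $\gamma$ is the core of a thin immersed annulus made of positive curves. On the annulus take a compactly supported area preserving field, directed along these curves and non-zero on the core. Push it forward to $B$, summing over preimages. The result is an area preserving field $Y_\gamma$ which vanishes near $Z$ and satisfies $\vartheta(Y_\gamma)\ge0$, with strict inequality along $\gamma$.

Let $Y_0$ be the Hamiltonian field of a function equal to $xy$ near each point of $Z$. By~\eqref{eq_form}, $\vartheta(Y_0)>0$ on a punctured neighborhood of $Z$. By Lemma~\ref{lemma_form}(2) and compactness, we can add to $Y_0$ large multiples of finitely many fields $Y_\gamma$ and obtain a field $Y_1$ with $\vartheta(Y_1)>0$ on $B\setminus Z$. Near $Z$ we still have $Y_1=x\partial_x-y\partial_y$.

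Take a small $\delta>0$ and the field $\delta Y_1$. In the discs of radius $\delta$ around $Z$, replace its Hamiltonian $\delta xy$ by $\phi(|b|)\,xy$. Here $\phi$ is a smooth positive function, equal to $\log\mu$ near $0$ and to $\delta$ near $\delta$, with
$$
t\,|\phi'(t)|\le\frac{c}{2C}\,\phi(t).
$$
Such a function exists because $\int_0^\delta dt/t=\infty$. The new field differs from $\phi\,(x\partial_x-y\partial_y)$ by at most $\frac{c}{2C}\phi\,|b|$. By~\eqref{eq_form}, $\vartheta$ is still positive on it away from $Z$.

Outside the discs the speed is $O(\delta)$. So, for small $\delta$, every orbit segment of duration one has small diameter and lies in a slope chart. Now (2) follows from Lemma~\ref{lemma_form}(1).
\end{proof}

Let $\hat q$ be the lift of $q$ to $M$ by parallel transport along the flow. In a slope chart the line field $E=L^5$ is spanned by the vertical vector $\mathbf e(b)=(1,U(b))^5$, and by (P4)
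\begin{equation}\label{eq_pairing}
\omega_V\big(\mathbf e(b),\mathbf e(b')\big)=\big(U(b')-U(b)\big)^5 .
\end{equation}
So $\hat q$ satisfies the turning condition everywhere except on the fibers over $Z$.

\section{The correction over the saddles}\label{sec_correction}

\begin{prop}\label{prop_turn}
There is $\tau>0$ such that $(*2)$ holds on $(M,\omega_\tau)$.
\end{prop}

\begin{proof}
We treat $L^u$ and $L^s$ in the same way. There are finitely many saddles in all, and we use the same constants for all of them. We start from $c$ and $C$ as in~\eqref{eq_saddle}, and choose $\mu$, $\e$ and $\tau$ in this order.

\medskip
\noindent{\it The choice of $\mu$.} Take $\mu$ so large that
\begin{equation}\label{eq_mu}
\Big(cz^{3/2}-2C\Big(\frac{1+z}{\mu}\Big)^{3/2}\Big)^5+\frac\nu\mu\Big(\frac12-2z\Big)>0
\quad\text{for all }z\ge0,\ \nu\in[\tfrac12,2].
\end{equation}
This is possible. For $z\le\frac18$ the first term is at least $-O(\mu^{-15/2})$, and the second is at least $1/(8\mu)$. For $z\ge\frac18$ and large $\mu$ the first term is at least $(c/2)^5z^{15/2}$, and the second is at least $-4z/\mu$.

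Let $q$ be given by Proposition~\ref{prop_q}. Around each point of $Z$ choose concentric open discs $D_0\Subset D_1\Subset D_2$. We take them so small that the discs of different points are disjoint, and that the backward orbit of $\overline{D_2}$ stays, for time one, in a neighborhood where the flow is linear and~\eqref{eq_saddle} holds. Over this neighborhood we identify $M$ with the product by $V/\Lambda$, using the flat structure. Let $\zeta$ be a smooth function with compact support in $D_2$ which equals $1$ on $D_1$.

\medskip
\noindent{\it The correction.} For $a=(x,y)\in D_2$ and $t\in\R/2\pi\Z$ put
$$
G(a,t)=\zeta(a)\Big(\e\Big(y+\frac x\mu\Big)\sin t-\frac{\e^2}{8\mu}\cos2t\Big).
$$
Let $\varphi^s_t$ be the time-$s$ map of the Hamiltonian $G(\cdot,t)$ on $(D_2,\Omega)$, and put
$$
h(a,t)=\int_0^1(\partial_tG)\big(\varphi_t^s(a),t\big)\,ds .
$$
Let $\chi\colon V\to\R$ be a linear function with $\chi(\Lambda)\subset2\pi\Z$, to be chosen below, and write $\chi=\omega_V(\mathbf w,\cdot)$. Consider the Hamiltonian $\tau\,G(a,\chi(v))$ on $(M,\omega_\tau)$. Its flow moves $v$ with velocity $\tau\,\partial_tG\cdot\mathbf w$. Since $\chi(\mathbf w)=0$, the flow preserves $t=\chi(v)$. So its time-one map is
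\begin{equation}\label{eq_kappa}
\kappa(a,v)=\big(\varphi^1_t(a),\ v+\tau\,h(a,t)\,\mathbf w\big),\qquad t=\chi(v).
\end{equation}
We do this over every point of $Z$, extend $\kappa$ by the identity, and put
$$
k=\kappa\circ\hat q\in\Symp_0(M,\omega_\tau).
$$

We check the turning condition at a point over $b\in B$. If $a=q(b)$ lies outside the discs $D_2$, it holds by~\eqref{eq_pairing} and Proposition~\ref{prop_q}. Let $a\in D_2$, and let $b'=\varphi_t^1(a)$ be the base point of $k(b,v)$. A vertical vector pairs trivially with horizontal ones, so~\eqref{eq_pairing} and~\eqref{eq_kappa} give
\begin{equation}\label{eq_Phi}
\omega_\tau\big(Dk\,\mathbf e(b),\mathbf e(b')\big)=\big(U(b')-U(b)\big)^5+\tau\,\chi(\mathbf e(b))\,\chi(\mathbf e(b'))\,\partial_th(a,t).
\end{equation}

\medskip
\noindent{\it The choice of $\e$.} We claim that for all small $\e>0$
\begin{equation}\label{eq_positive}
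\big(U(b')-U(b)\big)^5+\nu\,\e^{11/2}\,\partial_th(a,t)>0
\end{equation}
for all $a\in D_2$, all $t$ and all $\nu\in[\frac12,2]$.

On $D_2\setminus D_0$ the difference $U(a)-U(b)$ has a positive lower bound. As $\e\to0$ we have $b'\to a$ and $\partial_th\to0$ uniformly. So~\eqref{eq_positive} holds there for small $\e$.

Let $a=(x,y)\in D_0$. For small $\e$ the path $\varphi^s_t(a)$, $0\le s\le1$, stays in $D_1$, where the flow is a translation that preserves $y+x/\mu$. Thus
$$
b=\Big(\frac x\mu,\ \mu y\Big),\qquad b'=(x',y')=\Big(x+\e\sin t,\ y-\frac\e\mu\sin t\Big),
$$
and $h=\partial_tG$. Substituting $x=x'-\e\sin t$ we find
$$
\partial_th=-\e\Big(y+\frac x\mu\Big)\sin t+\frac{\e^2}{2\mu}\cos2t=\frac\e\mu\Big(\frac\e2-(x'+\mu y)\sin t\Big).
$$
Define $z\ge0$ by $\max(|x'|,\mu|y|)=\e z$. Then
$$
\partial_th\ge\frac{\e^2}{\mu}\Big(\frac12-2z\Big).
$$
Both $|y'|$ and $|x|/\mu$ are at most $\e(1+z)/\mu$. So~\eqref{eq_saddle} gives
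\begin{align*}
U(b')-U(b)&\ge c|x'|^{3/2}-C|y'|^{3/2}-C|x/\mu|^{3/2}+c|\mu y|^{3/2}\\
&\ge\e^{3/2}\Big(cz^{3/2}-2C\Big(\frac{1+z}\mu\Big)^{3/2}\Big).
\end{align*}
Hence the left side of~\eqref{eq_positive} is at least $\e^{15/2}$ times the left side of~\eqref{eq_mu}. This proves the claim. We fix such an $\e$.

\medskip
\noindent{\it The choice of $\tau$ and $\chi$.} Let $\chi_0\colon V\to\R$ be the coefficient of the monomial $(1,0)^5$ in the summand that contains $E$. Then $\chi_0(\mathbf e(b))=1$ throughout the slope chart. The linear functions with $\chi(\Lambda)\subset2\pi\Z$ form a lattice in $V^*$. So for every $R>0$ we can choose $\chi$ within a bounded distance of $R\chi_0$. Then $\chi(\mathbf e(b))=R+O(1)$ near the saddle. Take $R$ large, the same for all saddles, and put
$$
\tau=\e^{11/2}R^{-2}.
$$
Then $\tau\,\chi(\mathbf e(b))\,\chi(\mathbf e(b'))=\nu\,\e^{11/2}$ with $\nu\in[\frac12,2]$. By~\eqref{eq_positive} the expression~\eqref{eq_Phi} is positive, and $k$ turns $E$. Taking $L=L^s$ and $L=L^u$ we obtain $k_s$ and $k_u$ for the same form $\omega_\tau$.
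\end{proof}

\section{Proof of the Main Theorem~\ref{thm_main}}\label{sec_proof}

Let $M$ be the $38$-dimensional torus bundle of Section~\ref{sec_base}, with the form $\omega_\tau$ given by Proposition~\ref{prop_turn}. Propositions~\ref{prop_Psi} and~\ref{prop_turn} verify $(*)$. Theorem~\ref{thm_commutator} then gives a partially hyperbolic Hamiltonian diffeomorphism $F$ of $M$. For $n>19$ take any closed connected symplectic manifold $Q$ of dimension $2n-38$. The diffeomorphism $F\times id_Q$ is Hamiltonian, and it is partially hyperbolic with center bundle $E^c\oplus TQ$. \qed

\begin{proof}[Proof of Corollary~\ref{cor_main}]
Partial hyperbolicity is a $C^1$-open property. On a small neighborhood $\mathcal U$ of our example in $\Ham(M,\omega)$ it holds with one metric and one constant $\lambda>1$. Let $f\in\mathcal U$. At a point of period $j$ the line $E^u$ is an eigendirection of $Df^j$, which gives (1). The iterates of any arc of an unstable leaf become arbitrarily long, and long arcs tangent to a continuous line field have diameter bounded away from zero. This gives (2). The top Lyapunov exponent is at least $\log\lambda$ everywhere, so (3) follows from Pesin's entropy formula~\cite{P}.
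\end{proof}

\section{Final remarks}

\subsection{Robust transitivity}\label{sec_transitive}
Dolgopyat and Wilkinson~\cite{DW} proved that every partially hyperbolic symplectomorphism is a $C^1$-limit of stably accessible ones. By a theorem of Brin~\cite{Br}, an accessible volume preserving partially hyperbolic diffeomorphism is transitive. The theorem of~\cite{DW} is stated for the whole symplectomorphism group. However, the perturbations in its proof are supported in small balls, and so have zero flux. Applied to $F$, that proof gives a non-empty $C^1$-open set of transitive Hamiltonian diffeomorphisms. Unlike the results above, this statement relies on the construction in~\cite{DW} and not only on its conclusion.

\subsection{Center dynamics}
Let $g$ be any Hamiltonian diffeomorphism of a closed symplectic manifold. Then $F^j\times g$ is partially hyperbolic for large $j$. So every Hamiltonian diffeomorphism is a smooth factor of a partially hyperbolic Hamiltonian diffeomorphism.

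\subsection{Stable ergodicity}
The map $\Psi$ is not center bunched: its strong rates are $m_n^{\pm5}$, while the rates $m_n^{\pm3}$ occur in the center. We have no bunching estimate for $F$ either, so the criterion of Burns and Wilkinson~\cite{BW} is not available. We make no claim about stable ergodicity.

\subsection{Dimension}
The number $38=2+6\cdot6$ comes from the degree of $K$ and from the use of $\Sym^5$. The power has to be odd for the fiber to be symplectic, and it has to exceed $4$ for the fiber to dominate the base along $S$. On surfaces partially hyperbolic symplectomorphisms are Anosov, so the smallest conceivable dimension is four.

\begin{q}
Does some closed symplectic $4$-manifold carry a partially hyperbolic Hamiltonian diffeomorphism?
\end{q}

\begin{thebibliography}{BGHP}

\bibitem[A]{A} M.-C. Arnaud, {\it The generic symplectic $C^1$-diffeomorphisms of four-dimensional symplectic manifolds are hyperbolic, partially hyperbolic or have a completely elliptic periodic point.} Ergodic Theory Dynam. Systems 22 (2002).

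\bibitem[Ba]{Ba} A. Banyaga, {\it Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique.} Comment. Math. Helv. 53 (1978).

\bibitem[BT]{BT} P. Berger, D. Turaev, {\it On Herman's positive entropy conjecture.} Adv. Math. 349 (2019).

\bibitem[Bo]{Bo} J. Bochi, {\it Genericity of zero Lyapunov exponents.} Ergodic Theory Dynam. Systems 22 (2002).

\bibitem[BGHP]{BGHP} C. Bonatti, A. Gogolev, A. Hammerlindl, R. Potrie, {\it Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence.} Geom. Topol. 24 (2020).

\bibitem[Br]{Br} M. Brin, {\it Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature.} Funct. Anal. Appl. 9 (1975).

\bibitem[BW]{BW} K. Burns, A. Wilkinson, {\it On the ergodicity of partially hyperbolic systems.} Ann. of Math. 171 (2010).

\bibitem[C]{C} E. Calabi, {\it An intrinsic characterization of harmonic one-forms.} Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969.

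\bibitem[CW]{CW} P. Cohen, J. Wolfart, {\it Modular embeddings for some non-arithmetic Fuchsian groups.} Acta Arith. 56 (1990).

\bibitem[CP]{CP} S. Crovisier, R. Potrie, {\it Introduction to partially hyperbolic dynamics.} Lecture notes, ICTP, Trieste, 2015.

\bibitem[DW]{DW} D. Dolgopyat, A. Wilkinson, {\it Stable accessibility is $C^1$ dense.} Ast\'erisque 287 (2003).

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach, V. Po\'enaru, {\it Travaux de Thurston sur les surfaces.} Ast\'erisque 66--67 (1979).

\bibitem[Fl]{Fl} A. Floer, {\it Proof of the Arnold conjecture for surfaces and generalizations to certain K\"ahler manifolds.} Duke Math. J. 53 (1986).

\bibitem[Fr]{Fr} D. Fried, {\it Transitive Anosov flows and pseudo-Anosov maps.} Topology 22 (1983).

\bibitem[G]{G} A. Gogolev, {\it Surgery for partially hyperbolic dynamical systems I. Blow-ups of invariant submanifolds.} Geom. Topol. 22 (2018).

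\bibitem[GOR]{GOR} A. Gogolev, P. Ontaneda, F. Rodriguez Hertz, {\it New partially hyperbolic dynamical systems I.} Acta Math. 215 (2015).

\bibitem[Gou]{Gou} N. Gourmelon, {\it Adapted metrics for dominated splittings.} Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[HP]{HP} A. Hammerlindl, R. Potrie, {\it Partial hyperbolicity and classification: a survey.} Ergodic Theory Dynam. Systems 38 (2018).

\bibitem[HT]{HT} V. Horita, A. Tahzibi, {\it Partial hyperbolicity for symplectic diffeomorphisms.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006).

\bibitem[MS]{MS} D. McDuff, D. Salamon, {\it Introduction to symplectic topology.} Third edition, Oxford University Press, 2017.

\bibitem[Mc]{Mc} C. McMullen, {\it Triangle groups and Hilbert modular varieties.} Preprint.

\bibitem[N]{N} S. Newhouse, {\it Quasi-elliptic periodic points in conservative dynamical systems.} Amer. J. Math. 99 (1977).

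\bibitem[P]{P} Ya. Pesin, {\it Characteristic Lyapunov exponents and smooth ergodic theory.} Russian Math. Surveys 32 (1977).

\bibitem[SX]{SX} R. Saghin, Z. Xia, {\it Partial hyperbolicity or dense elliptic periodic points for $C^1$-generic symplectic diffeomorphisms.} Trans. Amer. Math. Soc. 358 (2006).

\bibitem[SS]{SS} R. Sturman, J. Stark, {\it Semi-uniform ergodic theorems and applications to forced systems.} Nonlinearity 13 (2000).

\bibitem[T]{T} P. Tomter, {\it Anosov flows on infra-homogeneous spaces.} Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970.

\end{thebibliography}
\end{document}
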